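\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\dist}{\operatorname{dist}}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Kempe islands and 4-colorings of graphs on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\sloppy

\begin{abstract}
A Kempe island in an embedded graph is a connected set of vertices to
which any 4-coloring of the other vertices extends after a few Kempe
changes, provided that the Kempe chains around it behave as they would
in the plane. We prove that when such islands are added one after
another on a surface of Euler genus $g$, all but $O(g)$ of them can be
colored. We then find Kempe islands using the strengthening of the Four
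Color Theorem due to Inoue, Kawarabayashi, Miyashita, Mohar, Thomassen
and Thorup. This gives the following results.
\begin{enumerate}
\item Every graph of Euler genus $g$ can be made 4-colorable by
  deleting $O(g)$ vertices.
\item Every $n$-vertex graph of Euler genus $g$ has an independent set
  of size at least $n/4-O(g)$.
\end{enumerate}
The first statement solves Albertson's four-color problem from 1981. In
both statements the linear dependence on $g$ is best possible.
\end{abstract}

\maketitle

\section{Introduction}

We are interested in how much of the Four Color
Theorem~\cite{AH89,RSST97} survives on surfaces other than the sphere.
For a graph $G$, let $\tau(G)$ be the least number of vertices whose
deletion leaves a properly 4-colorable graph. In 1981,
Albertson~\cite{Alb81} asked whether $\tau$ is bounded on the graphs
embeddable on any fixed surface. The question is known as
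\emph{Albertson's four-color problem} (see also~\cite{JT95,KT12}). As
far as we know, it has remained open even for the torus, and the best
general bound for $n$-vertex graphs of genus $g$ was $O(\sqrt{gn})$,
obtained by deleting enough vertices to make the graph
planar~\cite{DV95}.

\smallskip

With five colors the situation is well understood.
Thomassen~\cite{T93} proved that a graph on a fixed surface is
5-colorable if all its non-contractible cycles are long enough, so it
suffices to delete a few short cycles. This approach fails for four
colors, since Fisk~\cite{F78} found triangulations that are not
4-colorable although their non-contractible cycles are arbitrarily
long.

\smallskip

Several relaxations have been studied instead. Kawarabayashi and
Thomassen~\cite{KT12} partitioned every graph of genus $g$ into four
independent sets and a fifth set inducing components of size $O(g^2)$.
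Esperet and Ochem~\cite{EO16} reduced this size to $O(g)$, at the price
of allowing components of size 3 in the first four sets. Their tool was
the notion of an \emph{island}, a small set of vertices each having few
neighbors outside the set. Dvo\v r\'ak and Norin~\cite{DN17} used
islands to obtain 4-colorings with monochromatic components of bounded
size. Choi and Esperet~\cite{CE19} obtained 4-colorings in which three
classes are independent and the fourth has maximum degree $O(g)$. None
of these results bounds the total number of badly colored vertices in
terms of $g$.

\smallskip

We answer Albertson's question positively, by proving that
$\tau(G)=O(g)$ for every graph $G$ of Euler genus $g$
(Theorem~\ref{th:main}). In other words, the whole fifth set in the
theorem of Kawarabayashi and Thomassen can be chosen to have $O(g)$
vertices. The union of $g$ disjoint copies of $K_5$ shows that this is
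optimal up to a constant factor.

\smallskip

As in~\cite{EO16}, we delete islands one at a time and color them in
the reverse order. Our islands have to be colored properly, and this
requires Kempe changes. On a surface, two Kempe chains may leave an
island in an interlaced way that is impossible in the plane, and the
island may then be impossible to color. We show that

\begin{enumerate}
\item in any sequence of Kempe islands, all but $O(g)$ can be colored
  (Theorem~\ref{th:greedy});
\item a large graph whose cycles of length at most 5 are of a trivial
  kind has a suitable Kempe island, or can be cut along a short
  non-contractible curve (Theorem~\ref{th:island});
\item the other short cycles can be eliminated at the cost of $O(g)$
  vertices (Section~\ref{sec:short}).
\end{enumerate}

We use two computer-assisted results as black boxes: the Four Color
Theorem, and the recent theorem of Inoue, Kawarabayashi, Miyashita,
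Mohar, Thomassen and Thorup~\cite{IKMMTT} that planar triangulations
have linearly many reducible configurations or short separating cycles
(Theorem~\ref{th:ikmmtt}). The idea of performing random Kempe changes
on behalf of many configurations at once also comes from their paper.
The analysis of rings of length at most 5 goes back to
Birkhoff~\cite{B13}, and our passage from discs to surfaces is in the
spirit of Postle and Thomas~\cite{PT18}.

\section{Graphs on surfaces}

Graphs are finite and simple, and surfaces are compact, connected and
without boundary. The facts recalled below can be found in~\cite{MoTh}.
The \emph{Euler genus} $g$ of a surface $\Sigma$ is 2 minus its Euler
characteristic, and equals the dimension of $H_1(\Sigma;\ZZ_2)$. The
parity $\alpha\cdot\beta$ of the number of crossings of two closed
curves in general position defines a bilinear form on this space.

A \emph{noose} of an embedded graph $G$ is a simple closed curve meeting
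$G$ only in vertices, and its \emph{length} is the number of these
vertices. Any cycle can be perturbed into a noose of the same length.

If $g\ge1$, a contractible simple closed curve bounds a unique disc, and
we say that it \emph{encloses} what lies in the interior of this disc.
If three internally disjoint paths with the same ends form three
contractible cycles, then one of these cycles encloses the interior of
the remaining path.

Cutting $\Sigma$ along a non-contractible simple closed curve and
capping the boundary with discs produces either one surface of smaller
Euler genus, or two surfaces of positive Euler genera summing to $g$. We
call this operation \emph{surgery}.

\begin{lem}\label{lem:faces}
Let $G$ be embedded on a surface of Euler genus $g\ge1$, with no
non-contractible noose of length at most 2.
\begin{enumerate}[(i)]
\item Either some contractible noose of length at most 1 has vertices on
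  both sides, or every face is a disc bounded by a cycle.
\item If no edge can be added to the embedding while keeping $G$ simple,
  then $G$ is a triangulation.
\end{enumerate}
\end{lem}

\begin{proof}
No face contains a non-contractible curve, so a face that is not a disc
has at least two boundary components. A curve parallel to one of them
has vertices on both sides. If the boundary walk of a face repeats a
vertex, the noose through two of its corners at this vertex has vertices
on both sides. This proves (i).

In (ii), the first outcome of (i) would allow us to add an edge across
the noose, so all faces are bounded by cycles. Suppose that
$u_1,u_2,u_3,u_4$ are consecutive on a face of length at least 4. Then
$u_1u_3$ and $u_2u_4$ are edges. Closing them up through the face gives
two curves that cross exactly once. Hence there is a non-contractible
noose of length 2, a contradiction.
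\end{proof}

We will need to cut a triangulation open along few edges.

\begin{lem}\label{lem:cut}
Let $r\ge1$ be an integer, and let $T$ be an $N$-vertex triangulation of
a surface $\Sigma$ of Euler genus $g\ge1$, with no non-contractible
cycle of length at most $2r$. Then $T$ has a subgraph $H$ of minimum
degree at least 2, with at most $5N/r+21gr$ edges, such that
$\Sigma\setminus H$ is an open disc.
\end{lem}

\begin{proof}
Among the connected subgraphs whose cycles span $H_1(\Sigma;\ZZ_2)$,
choose $H$ with the fewest edges. Then $H$ has minimum degree at least
2. No non-zero element of its cycle space is null-homologous, since we
could delete one of its edges. So $|E(H)|=|V(H)|+g-1$ and $H$ has a
single face, which is a disc by Euler's Formula.

Call the vertices of degree at least 3 in $H$ \emph{branch vertices}; if
there are none, give this name to one arbitrary vertex of $H$. There are
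at most $2g$ branch vertices, and their degrees sum to at most $6g$. We
claim that

\smallskip

{\bf (1)} if $u,v\in V(H)$, $\dist_T(u,v)\le 2r$, and $v$ is at distance
more than $2r$ in $H$ from all branch vertices, then
$\dist_H(u,v)=\dist_T(u,v)$.

\smallskip

Suppose not, and choose a counterexample $u$ closest to $v$ in $T$. On a
shortest path from $v$ to $u$, let $w$ be the last vertex of $H$ before
$u$, and let $Q$ be the subpath from $w$ to $u$. Since
$\dist_H(v,w)=\dist_T(v,w)$, the distance in $H$ from $w$ to $u$, and to
each branch vertex, is larger than the length of $Q$. The cycle space of
$H\cup Q$ has dimension $g+1$, so it has a non-zero null-homologous
element $Z$, which contains $Q$. Starting from $w$, follow $Z$ in $H$
until $u$ or a branch vertex is reached. Delete the edges and inner
vertices of this path from $H\cup Q$. The resulting graph is connected,
its cycles still span $H_1(\Sigma;\ZZ_2)$, and it has fewer edges than
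$H$. This contradiction proves {\bf (1)}.

\smallskip

Say that $v\in V(H)$ is \emph{deep} if its distance in $H$ to every
branch vertex is more than $3r$. Let $v$ be deep, and let $S_i$ be the
set of vertices at distance $i$ from $v$ in $T$. By {\bf (1)}, for
$1\le i\le r$ the set $S_i$ contains exactly two vertices $a_i,b_i$ of
$H$, and $\dist_T(a_i,b_i)=2i$. Let $A$ be the component of $T[S_i]$
containing $a_i$.

Suppose that $A$ has at most $2i$ vertices. Then $b_i\notin A$, and all
cycles of $A$ are contractible. Every face of $T$ has zero or two edges
between $S_{i-1}$ and $A$, so the duals of these edges form disjoint
simple closed curves. One of them crosses $H$ exactly once, on the edge
from $a_i$ towards $v$. This curve is homotopic to a closed walk in $A$,
so it bounds a disc. As $H$ has minimum degree at least 2, the disc
contains a cycle of $H$, which is impossible. Hence $|S_i|>2i$, and the
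ball of radius $r$ around $v$ in $T$ has more than $r^2$ vertices.

Take a maximal set of deep vertices at pairwise distance more than $2r$
in $H$. By {\bf (1)} their balls of radius $r$ are disjoint, so there
are at most $(4r+1)N/r^2\le 5N/r$ deep vertices in total. At most
$2g+18gr$ vertices of $H$ are not deep, and the bound on $|E(H)|$
follows.
\end{proof}

\section{Kempe islands}\label{sec:kempe}

Consider $k\ge0$ points on a circle, called \emph{terminals}. A
\emph{coloring} of the terminals is any map $\kappa$ from them to
$\{1,2,3,4\}$. Let $\theta$ be one of the three partitions of the colors
into two pairs. A \emph{$\theta$-diagram} of $\kappa$ is a non-crossing
partition of the terminals in which the colors on each block belong to
one pair of $\theta$. Here non-crossing means that there are no
terminals $p,q,p',q'$, in this circular order, with $p,p'$ in one block
and $q,q'$ in another. A \emph{switch} of the diagram is a coloring
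obtained from $\kappa$ by choosing a set of blocks, possibly empty, and
exchanging the two colors of the pair on each chosen block.

A set $\CC$ of colorings is \emph{consistent} if for every
$\kappa\in\CC$ and every $\theta$, some $\theta$-diagram of $\kappa$ has
all its switches in $\CC$. A consistent set is closed under permutations
of the colors.

In a properly 4-colored graph, a \emph{$\theta$-chain} is a component of
the subgraph induced by one of the two pairs of $\theta$. If a graph is
drawn in a disc with the terminals on the boundary, its $\theta$-chains
define a $\theta$-diagram. Hence the colorings of the terminals that
extend to a proper 4-coloring of this graph form a consistent set.

\begin{lem}\label{lem:insert}
Let $\CC$ be a non-empty consistent set, and insert a new terminal $p$
on the circle. Let $\CC'$ be the set of extensions of members of $\CC$
in which the color of $p$ differs from the colors of the terminals next
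to $p$. Then $\CC'$ is non-empty and consistent.
\end{lem}

\begin{proof}
At most two colors are forbidden at $p$, so $\CC'\ne\emptyset$. Given
$\kappa\in\CC'$ and $\theta$, take a $\theta$-diagram of the restriction
of $\kappa$ whose switches are all in $\CC$. Merge $\{p\}$ with the
blocks of those terminals next to $p$ whose color is in the same pair as
$\kappa(p)$. The partition remains non-crossing, and all its switches
are in $\CC'$.
\end{proof}

A \emph{patch} is a plane graph $P$ in a closed disc, meeting the
boundary exactly in a set of vertices, its terminals. We require that
the other vertices, called \emph{inner}, induce a non-empty connected
graph, that no two terminals are adjacent, and that no terminal is
isolated.

Let $G$ be embedded on $\Sigma$. We say that $P$ \emph{occurs} at
$X\subseteq V(G)$ if the point set obtained from $P$ by removing the
terminals has an open neighborhood in the interior of the disc that
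embeds in $\Sigma$ as follows. The inner vertices are mapped onto $X$,
the edges of $P$ are mapped onto the edges of $G$ with an end in $X$,
and the edges at any one terminal are mapped to edges with a common end
outside $X$. The terminal \emph{represents} this vertex; several
terminals may represent the same vertex. Since only a neighborhood is
involved, occurrences are not affected by surgery along a curve disjoint
from $G$.

For example, a patch with $d$ terminals occurs at every vertex of degree
$d$. Also, if a cycle or noose has length $k$, then a patch with at most
$k$ terminals occurs at each component of the subgraph induced by the
vertices it encloses.

A coloring of the terminals is \emph{legal} if consecutive terminals
representing adjacent vertices have distinct colors. The set $X$,
together with its patch $P$, is a \emph{Kempe island} of $G$ if every
non-empty consistent set of legal colorings contains a coloring that
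extends to a proper 4-coloring of $P$.

\begin{lem}\label{lem:hered}
If $X$ is a Kempe island of $G$ and $S\subseteq V(G)\setminus X$, then
$X$ is a Kempe island of $G-S$, once the terminals representing vertices
of $S$ are deleted.
\end{lem}

\begin{proof}
Given a non-empty consistent set of legal colorings of the remaining
terminals, reinsert the deleted terminals one at a time using
Lemma~\ref{lem:insert}. All the resulting colorings are legal, so one of
them extends to the original patch. Its restriction extends to the
smaller patch.
\end{proof}

The next lemma is essentially due to Birkhoff~\cite{B13}. It will be
important that (ii) requires no edges between the vertices represented
by the terminals.

\begin{lem}\label{lem:small}
Let $P$ be a patch with terminals $t_0,\dots,t_{k-1}$ occurring at $X$.
\begin{enumerate}[(i)]
\item If $k\le3$, every coloring of the terminals extends to $P$.
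\item If $k\le4$, then $X$ is a Kempe island.
\item If $k=5$ and the terminals represent the vertices of a 5-cycle in
  order, then either $X$ is a Kempe island, or every proper coloring of
  this cycle with three colors extends to $P$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Outside the disc, identify the terminals of equal color and join the
others by edges. The result is planar and loopless. Apply the Four Color
Theorem and permute the colors.

\smallskip

(ii) Let $k=4$, let $\CC$ be consistent, and let $\kappa\in\CC$. If two
consecutive terminals have the same color, then $\kappa$ extends as in
(i). Otherwise, choose $\theta$ with the colors of $t_0,t_2$ in one pair
and those of $t_1,t_3$ in the other. By symmetry, we can assume that
$t_0$ and $t_2$ lie in distinct blocks of the diagram given by
consistency. Switching $\{t_0\}$ and permuting colors, we see that $\CC$
contains all proper colorings of the cycle $t_0t_1t_2t_3$ in which $t_1$
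and $t_3$ agree, or all those in which they differ. Add this cycle to
$P$, identify or join $t_1$ and $t_3$ accordingly, and apply the Four
Color Theorem.

\smallskip

(iii) Take indices modulo 5. Up to a permutation of the colors there are
ten legal colorings. In $A_i$, three colors are used and that of $t_i$
is not repeated. In $B_i$, four colors are used and $t_{i-1},t_{i+1}$
agree. Let $\CC$ be a non-empty consistent set of legal colorings. The
colorings
\[
(3,1,2,1,2),\quad (3,1,2,3,2),\quad (3,1,4,3,2),\quad (3,1,4,1,2)
\]
are $A_0,A_1,B_4,B_2$. For $\theta=\{\{1,3\},\{2,4\}\}$, every
$\theta$-diagram of any of them has $\{t_2\}$ or $\{t_3\}$ as a block.
By symmetry we obtain:

\smallskip

{\bf (2)} if $\CC$ contains a term of the circular sequence
$(A_i,A_{i+1},B_{i+4},B_{i+2})$, then it contains one of the two
neighboring terms.

\smallskip

So if $\CC$ contains no $A_i$ then it contains every $B_i$, and if it
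contains no $B_i$ then it contains every $A_i$. Suppose that it contains
some but not all of the $A_i$, say $A_0\in\CC$ and $A_1\notin\CC$. Then
$B_2\in\CC$. Either $A_4\in\CC$, or {\bf (2)} with $i=4$ and $i=3$ gives
$B_3,B_0\in\CC$. Thus, up to rotation, $\CC$ includes one of the sets
\[
\{A_0,\dots,A_4\},\quad \{A_0,A_4,B_2\},\quad \{A_0,B_0,B_2,B_3\},\quad
\{B_0,\dots,B_4\}.
\]

Let $\mathcal E$ be the set of legal colorings that extend to $P$. It is
consistent, as we see by adding the cycle $t_0\dots t_4$ to $P$. Now, in
the outer face, add a vertex adjacent to all terminals, or identify
$t_1$ with $t_3$, or add the edges $t_0t_2$ and $t_0t_3$. The Four Color
Theorem shows that $\mathcal E$ meets each of the first three sets
above. If it also meets the fourth, then $X$ is a Kempe island.
Otherwise $\mathcal E$ contains no $B_i$, so it contains every $A_i$.
\end{proof}

The set $\{B_0,\dots,B_4\}$ is itself consistent: for $(3,1,4,1,2)$, use
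the diagrams $t_0t_1|t_2t_4|t_3$, $t_3t_4|t_0t_2|t_1$ and
$t_1t_2t_3|t_4t_0$. By Lemma~\ref{lem:insert}, it follows that

\smallskip

{\bf (3)} for every $k\ge5$, there is a non-empty consistent set of
proper colorings of the $k$-cycle, each of which uses all four colors.

\smallskip

We now show that few Kempe islands can fail to be colored.

\begin{thm}\label{th:greedy}
For every integer $\ell$ there is a constant $c(\ell)$ with the
following property. Let $G$ be embedded on a surface of Euler genus
$g\ge1$, and let $V(G)$ be the disjoint union of $X_0,X_1,\dots,X_m$.
Assume that $G[X_0]$ is 4-colorable, and that for each $j\ge1$ the set
$X_j$ is a Kempe island of $G[X_0\cup\dots\cup X_j]$ with at most $\ell$
terminals. Then $G$ can be made 4-colorable by deleting at most
$c(\ell)g$ of the islands $X_1,\dots,X_m$, each having at least four
terminals.
\end{thm}

\begin{proof}
Accept $X_0$. For $j=1,\dots,m$ in turn, accept $X_j$ if, together with
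the sets already accepted, it induces a 4-colorable graph, and reject it
otherwise. By Lemma~\ref{lem:small}(i), rejected islands have at least
four terminals. Let $F$ be the 4-colorable graph induced by all accepted
sets, and let $J$ be the set of indices of the rejected islands. We have
to bound $|J|$.

For $j\in J$, let $P_j$ be the patch of $X_j$ with the terminals not
representing vertices of $F$ deleted. By Lemma~\ref{lem:hered}, it still
defines a Kempe island. Any proper 4-coloring $\varphi$ of $F$ induces a
legal coloring $\varphi_j$ of the terminals of $P_j$. Moreover,

\smallskip

{\bf (4)} $\varphi_j$ does not extend to $P_j$.

\smallskip

Indeed, the restriction of $\varphi$ to the sets accepted before $X_j$
would otherwise extend to $X_j$, and $X_j$ would have been accepted.

\smallskip

Fix $\varphi$ and $\theta$. The $\theta$-chains of $F$ partition the
terminals of each $P_j$. Say that $j\in J$ is \emph{crossed} if this
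partition is not non-crossing. We claim that

\smallskip

{\bf (5)} at most $2g$ indices are crossed.

\smallskip

For each crossed $j$, choose terminals $p,q,p',q'$ in this circular
order and distinct chains $U_j,W_j$, such that $p,p'$ represent vertices
of $U_j$ and $q,q'$ represent vertices of $W_j$. Let $\alpha_j$ be a
closed curve consisting of a path of $P_j$ from $p$ to $p'$ through
$X_j$ and a path of $U_j$, possibly trivial. Define $\beta_j$ in the
same way from $q,q'$ and $W_j$. These two curves meet only in $G[X_j]$.
In the disc of $P_j$, the two paths have interlaced ends, so after a
small perturbation near their common part they cross an odd number of
times. The same perturbation can be made in the surface, and hence
$\alpha_j\cdot\beta_j=1$.

By considering a random choice, we can split the $\theta$-chains into
two classes so that $U_j$ and $W_j$ lie in different classes for at
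least half of the crossed indices. Keep only these indices, and exchange
names so that $U_j$ always lies in the first class. For $i\ne j$ the
curves $\alpha_i$ and $\beta_j$ are now disjoint, because $X_i$, $X_j$,
$U_i$ and $W_j$ are pairwise disjoint. So $(\alpha_i\cdot\beta_j)$ is an
identity matrix. The curves $\alpha_j$ are therefore linearly
independent in homology, and there are at most $g$ of them. This proves
{\bf (5)}.

\smallskip

For $j\in J$, let $R^j_0$ be the set of colorings of the terminals of
$P_j$ that extend to $P_j$ or are not legal. Let $R^j_{i+1}$ be the set
of colorings for which there is a $\theta$ such that every
$\theta$-diagram has a switch in $R^j_i$. These sets increase with $i$,
so they are constant from $d=4^\ell$ on. The complement of $R^j_d$ is
then a consistent set of legal colorings, none of which extends. Since
$X_j$ is a Kempe island, this complement is empty.

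Suppose that $i\ge1$, and that some proper 4-coloring $\varphi$ of $F$
satisfies $\varphi_j\in R^j_i$ for $M\ge12g$ indices $j$. The same
$\theta$ witnesses this for at least $M/3$ of them, and by {\bf (5)} at
least $M/3-2g\ge M/6$ of those are not crossed. Exchange the two colors
on each $\theta$-chain of $F$ independently with probability $\tfrac12$,
and call the resulting proper coloring $\varphi'$. If $j$ is not
crossed, the chains define a $\theta$-diagram of $\varphi_j$, and
$\varphi'_j$ is a uniformly random switch of it. So for each of our
$M/6$ indices, $\varphi'_j\in R^j_{i-1}$ with probability at least
$2^{-\ell}$. Hence some $\varphi'$ satisfies $\varphi'_j\in R^j_{i-1}$
for at least $M/(6\cdot2^\ell)$ indices.

Set $c(\ell)=12(6\cdot2^\ell)^d$, and suppose that $|J|>c(\ell)g$.
Starting from any proper 4-coloring of $F$ and applying this step $d$
times, we obtain $\varphi$ and $j$ with $\varphi_j\in R^j_0$. As
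$\varphi_j$ is legal, this contradicts {\bf (4)}.
\end{proof}

When the islands are pairwise non-adjacent, their sizes do not matter.

\begin{cor}\label{cor:level}
Let $G$ be embedded on a surface of Euler genus $g\ge1$, and let
$Y\subseteq V(G)$. If every component of $G[Y]$ is a Kempe island of $G$
with at most 5 terminals, then $\tau(G)\le\tau(G-Y)+5c(5)g$.
\end{cor}

\begin{proof}
Delete $\tau(G-Y)$ vertices outside $Y$ so as to make $G-Y$ 4-colorable.
Apply Lemma~\ref{lem:hered} and Theorem~\ref{th:greedy}. Instead of
deleting an island given by the theorem, delete its at most 5 neighbors,
and color it using the Four Color Theorem.
\end{proof}

\section{Kempe islands in graphs on surfaces}\label{sec:island}

We first recall some terminology from~\cite{RSST97}. A
\emph{configuration} $K$ is a connected near-triangulation with a
prescribed degree at each vertex. Its \emph{free completion} $Q$ is a
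triangulated disc whose inner vertices are those of $K$ and have the
prescribed degrees. The boundary cycle of $Q$ is the \emph{ring}.

The configuration \emph{appears} in a triangulation $T$ if it is an
induced subgraph of $T$, its finite faces are faces of $T$, and its
vertices have the prescribed degrees in $T$. In this case $Q$ maps into
$T$. Its interior is mapped homeomorphically onto the union of $V(K)$
and the open edges and faces incident with $V(K)$, and the ring is
mapped to a closed walk avoiding $K$. Finally, $K$ is \emph{D-reducible}
if every non-empty consistent set of proper colorings of the ring
contains one that extends to $Q$.\footnote{In~\cite{RSST97}, consistency
is expressed with 3-edge-colorings and signed matchings. In a consistent
set of proper colorings in our sense, consecutive vertices with colors
in the same pair share a block. Each diagram can then be coarsened until
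its blocks are the regions cut out by a non-crossing perfect matching of
the ring edges whose ends have colors in different pairs. Under Tait's
correspondence this gives the definition of~\cite{RSST97}.}

A cycle in a planar triangulation is \emph{obstructing} if it has length
at most 4 and at least one vertex on each side, or length 5 and at least
two vertices on each side.

\begin{thm}[Inoue et al.~\cite{IKMMTT}]\label{th:ikmmtt}
There are $\varepsilon>0$ and a finite set $\mathcal D$ of D-reducible
configurations such that the following holds for all large enough $N$.
In every planar triangulation with $N$ vertices, either $\varepsilon N$
pairwise vertex-disjoint configurations from $\mathcal D$ appear, or
there are $\varepsilon N$ distinct obstructing cycles.
\end{thm}

The result of~\cite{IKMMTT} also makes the configurations non-touching
and the cycles non-crossing, but we will not need this. In a
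triangulated disc, call a cycle \emph{obstructing} if it has length at
most 4 and encloses a vertex, or has length 5 and encloses at least two
vertices.

\begin{lem}\label{lem:disc}
There is an integer $s$ with the following property. Let $D$ be a
triangulated disc with a boundary cycle of length $k$ and more than $sk$
inner vertices. Then either a configuration from $\mathcal D$ appears on
inner vertices of $D$, or $D$ has an obstructing cycle enclosing at most
$5s$ vertices.
\end{lem}

\begin{proof}
Assume first that $D$ has no obstructing cycle, except possibly its
boundary. Denote the boundary vertices by $(i,0)$, $i\in\ZZ_k$. For
$j=1,2$, add vertices $(i,j)$, and join $(i,j)$ to $(i+1,j)$, $(i,j-1)$
and $(i+1,j-1)$. Then add a vertex $z$ adjacent to every $(i,2)$. This
gives a planar triangulation $T$. The new edges not incident with $z$
form a graph of maximum degree at most 6 on $3k$ vertices.

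We claim that only $O(k)$ cycles $C$ of length at most 5 contain a new
vertex. If $z\in C$, then $C-z$ is a path of at most three new edges,
and there are $O(k)$ such paths. Otherwise the new edges of $C$ form $C$
itself or a single path of length at least 2, since two separate paths
would force $C$ to have at least six edges. Again there are $O(k)$
choices. The rest of $C$, if any, is a path of $D$ of length at most 3
with prescribed ends $u,w$.

There is at most one such path of length 1. There are at most three of
length 2, since four common neighbors of $u$ and $w$ would give two
obstructing 4-cycles in $D$. If the path has length 3, then the new path
has length 2, so $uw$ is a boundary edge. The path and $uw$ then form a
4-cycle, which is the boundary of $D$ or bounds two triangles, one of
them incident with $uw$. This leaves at most three choices, and the
claim follows.

Thus $T$ has $O(k)$ obstructing cycles. If $s$ is large enough,
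Theorem~\ref{th:ikmmtt} gives more than $3k+1$ disjoint configurations,
and one of them uses only inner vertices of $D$.

In the remaining case, choose an obstructing cycle of $D$ whose disc is
minimal. If it encloses more than $5s$ vertices, apply the first case to
this disc.
\end{proof}

An embedded graph is \emph{tame} if
\begin{enumerate}
\item[\bf (T1)] every cycle of length 3 or 4 bounds a disc consisting of
  one or two triangular faces, and
\item[\bf (T2)] every cycle of length 5 bounds a disc with at most one
  vertex in its interior.
\end{enumerate}
Tameness is preserved by deleting vertices, and by surgery along a
non-contractible curve disjoint from the graph. A tame graph may have
long faces. We will place an auxiliary vertex in each of them in order
to find a configuration. By Lemma~\ref{lem:insert}, these vertices never
have to be colored together with the rest of the graph.

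\begin{thm}\label{th:island}
There are integers $\ell$, $r$ and $a\ge2r$ with the following property.
Let $G$ be a tame graph on a surface of Euler genus $g\ge1$, with no
non-contractible noose of length at most $2r$. If $G$ has more than $ag$
vertices, then it has a Kempe island with at most one terminal, or a
Kempe island with at most $\ell$ vertices and at most $\ell$ terminals.
\end{thm}

\begin{proof}
Let $s$ be given by Lemma~\ref{lem:disc}, and set $r=10(2s+1)$ and
$a=42r(2s+1)$. Let $\ell\ge5s$ be at least the number of vertices of the
free completion of every member of $\mathcal D$.

By Lemma~\ref{lem:small}(ii), we can assume that $G$ has minimum degree
at least 5, and that no noose of length at most 1 encloses a vertex. By
Lemma~\ref{lem:faces}(i) all faces are discs bounded by cycles, and by
{\bf (T1)} none has length 4. In each face of length at least 5, add a
vertex adjacent to the whole boundary. Call the added vertices
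\emph{hubs}, and the vertices of $G$ \emph{real}. We obtain a
triangulation $T$ with $N>ag$ vertices and no non-contractible cycle of
length at most $2r$. The hubs are pairwise non-adjacent and have degree
at least 5, and $G$ is an induced subgraph of $T$.

Let $H$ be given by Lemma~\ref{lem:cut}. Our choice of $r$ and $a$
ensures that $(2s+1)|E(H)|<N$. Cutting along $H$ gives a triangulated
disc $D$ with a boundary of length $k=2|E(H)|$ and at least
$N-|E(H)|>sk$ inner vertices. Since $H$ has minimum degree at least 2,
distinct edges at a vertex of $D$ come from distinct edges of $T$. So
$D$ is simple, and its cycles of length at most 5 correspond to cycles
of $T$. We apply Lemma~\ref{lem:disc} to $D$.

\smallskip

Assume first that we obtain an obstructing cycle $C$ enclosing at most
$5s$ vertices. Suppose that $C$ has five real vertices. By {\bf (T2)} it
encloses at most one real vertex. If there is one, it is adjacent to all
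of $C$, and $C$ encloses no hub. If there is none, every enclosed hub is
adjacent to all of $C$, so there is at most one. In both cases $C$ is
not obstructing, a contradiction.

So $C$ has at most four real vertices. As every hub has at least five
real neighbors, $C$ encloses a real vertex. At any component of the
subgraph of $G$ induced by the enclosed real vertices, there occurs a
patch with at most four terminals. This component is a Kempe island by
Lemma~\ref{lem:small}(ii).

\smallskipAssume now that we obtain a configuration $K$, with free completion $Q$.
By {\bf (3)}, a single vertex of degree at least 5 is not D-reducible.
Since $K$ is connected, it follows that it contains a real vertex. Let
$X$ be the vertex set of a component of the subgraph induced by the real
vertices of $K$. Let $P$ be the subgraph of $Q$ formed by $X$ and the
edges that correspond to edges of $G$ with an end in $X$. Then $P$ is a
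patch occurring at $X$ in $G$, and its terminals lie on the ring of $Q$.

Let $\CC$ be a non-empty consistent set of legal colorings of these
terminals. Insert the other vertices of the ring one at a time using
Lemma~\ref{lem:insert}. Consider two consecutive vertices of the ring.
If both are terminals of $P$, they represent real vertices that are
adjacent in $T$, hence in $G$, so their colors differ. Otherwise their
colors were made distinct when the later one was inserted. We thus have
a non-empty consistent set of proper colorings of the ring. One of them
extends to $Q$, and its restriction is a member of $\CC$ that extends to
$P$. Hence $X$ is a Kempe island.
\end{proof}

Theorems~\ref{th:greedy} and~\ref{th:island} settle the case of tame
graphs.

\begin{thm}\label{th:tame}
There is a constant $b$ such that $\tau(G)\le bg$ for every tame graph
$G$ on a surface of Euler genus $g\ge1$.
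\end{thm}

\begin{proof}
Call a Kempe island \emph{good} if it is as in Theorem~\ref{th:island}.
We prove by induction on $g+|V(G)|$ that there is a set $S$ of at most
$a(2g-1)$ vertices such that $G-S$ can be reduced to a planar graph by
repeatedly deleting a good island.

If $|V(G)|\le ag$, take $S=V(G)$. If there is a non-contractible noose
of length at most $2r$, put its vertices in $S$, perform surgery along
it, and apply induction on each resulting surface other than a sphere.
The bound holds because $2r\le a$, and because
$(2g_1-1)+(2g_2-1)+1=2g-1$ when $g_1+g_2=g$. The islands found after
surgery are also islands in the original embedding. In the remaining
case, Theorem~\ref{th:island} gives a good island $X$. Let $S$ be
obtained by induction from $G-X$. By Lemma~\ref{lem:hered}, $X$ is a
good island of $G-S$, which completes the induction.

Now apply Theorem~\ref{th:greedy} to $G-S$. Take for $X_0$ the vertex
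set of the final planar graph, and list the islands in the reverse order
of their deletion. The islands that have to be deleted have at least
four terminals, so each has at most $\ell$ vertices. Thus
$\tau(G)\le 2ag+\ell c(\ell)g$.
\end{proof}

\section{Short cycles}\label{sec:short}

It remains to reduce the general case to tame graphs. We can only afford
a bounded number of applications of Corollary~\ref{cor:level}, and we
will use three.

\begin{thm}\label{th:main}
There is an absolute constant $q$ such that every graph embeddable on a
surface of Euler genus $g$ has a set of at most $qg$ vertices whose
deletion leaves a 4-colorable graph.
\end{thm}

\begin{proof}
The case $g=0$ is the Four Color Theorem. Set $c=5c(5)$ and
$q_0=10+b+3c$. We prove by induction on $g\ge1$ that
$\tau\le q_0(2g-1)$ for every graph embedded on a surface of Euler genus
$g$.

Adding edges does not decrease $\tau$, so we can assume that the
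embedding is edge-maximal. If there is a non-contractible noose of
length at most 10, delete its vertices, perform surgery, and apply
induction. Otherwise, by Lemma~\ref{lem:faces}(ii), we have a
triangulation $T$ in which all cycles of length at most 10 are
contractible. We will show that $\tau(T)\le(b+3c)g$.

\smallskip

\noindent{\bf Step 1.} Choose a maximal set $Y$ of vertices such that
every face of $G_1=T-Y$ is a disc bounded by a cycle of length 3 or 4.
No cycle of length at most 4 in $G_1$ encloses a vertex of $G_1$, since
the enclosed vertices could be added to $Y$. Each component of $T[Y]$
lies in a face of $G_1$, so Lemma~\ref{lem:small}(ii) and
Corollary~\ref{cor:level} give
\[
\tau(T)\le\tau(G_1)+cg.
\]

\noindent{\bf Step 2.} Let $uvwx$ bound a face of $G_1$. There is no
path of length at most 2 from $u$ to $w$ in $G_1$ other than $uvw$ and
$uxw$. Indeed, with such a path, one of the three resulting cycles would
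enclose $v$ or $x$. Hence adding one \emph{diagonal} to each face of
length 4 gives a simple triangulation $T_1$. Its cycles of length at
most 5 are homotopic to closed walks of length at most 10 in $T$, so
they are contractible.

Choose a set $Y_1$ in $T_1$ as in Step 1. Every face of length 4 of
$T_1-Y_1$ contains a vertex of $Y_1\subseteq V(G_1)$. Its boundary is
therefore not a cycle of $G_1$, and so contains a diagonal. Let $E$ be
the set of all diagonals lying on the boundary of a face of length 4 of
$T_1-Y_1$, and let $G_2=T_1-Y_1-E$. The graph $T_1-E$ contains $G_1$. By
Lemma~\ref{lem:small}(ii), the components of $T_1[Y_1]$ are Kempe
islands of $T_1-E$. Therefore
\[
\tau(G_1)\le\tau(T_1-E)\le\tau(G_2)+cg.
\]

No cycle of length at most 4 in $G_2$ encloses a vertex of $G_2$.
Moreover, a 4-cycle of $G_2$ does not bound a face of $T_1-Y_1$, by the
definition of $E$. So it bounds two triangular faces of $T_1-Y_1$, and
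the edge between them is not in $E$. We have shown that

\smallskip

{\bf (6)} $G_2$ satisfies {\bf (T1)}, and all its 5-cycles are
contractible.

\smallskip

\noindent{\bf Step 3.} We maintain an embedded graph $G$ with
$\tau(G_2)\le\tau(G)$, and an induced subgraph $G^-$ having the two
properties in {\bf (6)}. In addition, every component of $G-V(G^-)$ is a
Kempe island of $G$ with at most five terminals, lying in a face of
$G^-$ that is a disc bounded by a 5-cycle. Initially $G=G^-=G_2$.

Suppose that $G^-$ is not tame. Choose a 5-cycle $C$ of $G^-$ enclosing
as many vertices of $G^-$ as possible; there are at least two. The cycle
$C$ has no chord, since these vertices would otherwise be enclosed by
shorter cycles. Consider the components of the subgraph induced by the
vertices of $G$ enclosed by $C$.

If they are all Kempe islands, delete the enclosed vertices from $G^-$
and leave $G$ unchanged. All the required properties are preserved.

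Otherwise, by Lemma~\ref{lem:small}, one component is adjacent to all of
$C$, and every proper 3-coloring of $C$ extends to it. Any other
component has at most two neighbors on $C$, so these colorings extend to
all the enclosed vertices. In both $G$ and $G^-$, replace the enclosed
vertices by one vertex $h$ adjacent to all of $C$.

This does not decrease $\tau(G)$. To see this, take an optimal set of
deleted vertices in the new graph, and a 4-coloring of the rest. If $h$
is deleted, some color appears at most once on $C$. Give this color to
$h$, and instead delete the vertex of $C$ carrying it, if any. So we can
assume that $h$ is colored. Give the deleted vertices of $C$ temporary
colors, different from those of $h$ and of their two neighbors on $C$.
The resulting 3-coloring of $C$ extends to the vertices that $h$
replaced, as required.

We also check that {\bf (6)} is preserved in $G^-$. A path $uhw$ is
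homotopic to a path of length at most 2 on $C$, so all cycles of length
at most 5 remain contractible. As $C$ has no chord, every triangle
through $h$ bounds a face. Consider a 4-cycle $uhwx$. If $uw$ is an edge
of $C$, the cycle bounds the two faces $uhw$ and $uwx$. Otherwise, let
$uvw$ be a path on $C$. If $x=v$, the cycle bounds the faces $uhv$ and
$vhw$. If $x\ne v$, then before the replacement the 4-cycle $uvwx$
bounded two triangular faces. Since $C$ has no chord, their common edge
is $vx$, and $x\notin C$. Replacing $v$ by $x$ in $C$ then gives a
5-cycle enclosing more vertices of $G^-$, contrary to the choice of $C$.

In both cases the number of vertices of $G^-$ decreases, so the process
ends with $G^-$ tame. By Corollary~\ref{cor:level} and
Theorem~\ref{th:tame},
\[
\tau(G_2)\le\tau(G)\le\tau(G^-)+cg\le(b+c)g.
\]
Together with Steps 1 and 2, this gives $\tau(T)\le(b+3c)g$. The theorem
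follows with $q=2q_0$.
\end{proof}

Giving a fifth color to the deleted vertices, we obtain a common
strengthening of the 5-coloring results of~\cite{KT12} and~\cite{EO16}
described in the introduction.

\begin{cor}
The vertices of every graph of Euler genus $g$ can be partitioned into
four independent sets and a set of size at most $qg$. In particular, if
the graph has $n$ vertices, it has an independent set of size at least
$(n-qg)/4$.
\end{cor}

The union of $g$ disjoint copies of $K_5$ and any number of disjoint
copies of $K_4$ has Euler genus at most $g$, satisfies $\tau=g$, and has
independence number $(n-g)/4$. So only the value of $q$ can be improved.

\medskip

\noindent\textbf{Remark.} Our constant $q$ is very large. In particular,
the proof does not decide Albertson's more precise conjecture that three
vertices suffice on the torus. Also, the deleted vertices may have large
degree. We do not know whether every graph of Euler genus $g$ has a
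4-coloring in which the number of monochromatic \emph{edges} is bounded
in terms of $g$.

\begin{thebibliography}{99}

\bibitem{Alb81} M.O.~Albertson, \emph{Open Problem 2}, in: The Theory
  and Applications of Graphs (G.~Chartrand et al., eds.), Wiley, 1981,
  p.~609.

\bibitem{AH89} K.~Appel and W.~Haken, \emph{Every Planar Map is Four
  Colorable}, Contemp. Math. {\bf 98}, Amer. Math. Soc., 1989.

\bibitem{B13} G.D.~Birkhoff, \emph{The reducibility of maps}, Amer. J.
  Math. {\bf 35} (1913), 115--128.

\bibitem{CE19} I.~Choi and L.~Esperet, \emph{Improper coloring of graphs
  on surfaces}, J. Graph Theory {\bf 91} (2019), 16--34.

\bibitem{DV95} H.N.~Djidjev and S.M.~Venkatesan, \emph{Planarization of
  graphs embedded on surfaces}, Proceedings of WG 1995, Lecture Notes in
  Comput. Sci. {\bf 1017}, 62--72.

\bibitem{DN17} Z.~Dvo\v r\'ak and S.~Norin, \emph{Islands in
  minor-closed classes. I. Bounded treewidth and separators},
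  arXiv:1710.02727.

\bibitem{EO16} L.~Esperet and P.~Ochem, \emph{Islands in graphs on
  surfaces}, SIAM J. Discrete Math. {\bf 30} (2016), 206--219.

\bibitem{F78} S.~Fisk, \emph{The nonexistence of colorings}, J. Combin.
  Theory Ser. B {\bf 24} (1978), 247--248.

\bibitem{IKMMTT} Y.~Inoue, K.~Kawarabayashi, A.~Miyashita, B.~Mohar,
  C.~Thomassen, and M.~Thorup, \emph{The Four Color Theorem with
  linearly many reducible configurations and near-linear time coloring},
  arXiv:2603.24880.

\bibitem{JT95} T.R.~Jensen and B.~Toft, \emph{Graph Coloring Problems},
  Wiley, 1995.

\bibitem{KT12} K.~Kawarabayashi and C.~Thomassen, \emph{From the plane
  to higher surfaces}, J. Combin. Theory Ser. B {\bf 102} (2012),
  852--868.

\bibitem{MoTh} B.~Mohar and C.~Thomassen, \emph{Graphs on Surfaces},
  Johns Hopkins University Press, 2001.

\bibitem{PT18} L.~Postle and R.~Thomas, \emph{Hyperbolic families and
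  coloring graphs on surfaces}, Trans. Amer. Math. Soc. Ser. B {\bf 5}
  (2018), 167--221.

\bibitem{RSST97} N.~Robertson, D.~Sanders, P.~Seymour, and R.~Thomas,
  \emph{The four-colour theorem}, J. Combin. Theory Ser. B {\bf 70}
  (1997), 2--44.

\bibitem{T93} C.~Thomassen, \emph{Five-coloring maps on surfaces}, J.
  Combin. Theory Ser. B {\bf 59} (1993), 89--105.

\end{thebibliography}

\end{document}
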